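\documentclass{article}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation*}{Notation}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\proj}{{\mathbb P}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Stab}{{\rm Stab}^{\dagger}}
\newcommand{\Aut}{{\rm Aut}^{\dagger}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\RHom}{{\rm RHom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\im}{{\rm Im}\,}

\begin{document}
\title{On degenerations of stability conditions and the boundary of the K\"ahler moduli of a $K3$ surface}
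\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
One-parameter degenerations of Bridgeland stability conditions over the K\"ahler moduli of a projective $K3$ surface are studied.
It is shown that a degeneration whose monodromy has infinite order on cohomology is, after base change, a large volume limit of a twisted Fourier-Mukai partner along a nef line bundle $L$.
The objects which become light and the monodromy functor are determined.
The natural transformations from the identity to the powers of the monodromy form the section ring of $L$.
As a consequence, the Baily-Borel compactification of the K\"ahler moduli is constructed from degenerations of stability conditions.
This answers a question of Ma.
\end{abstract}

\section{Introduction}\label{intro}

We fix a projective $K3$ surface $S$ over $\C$.
Its K\"ahler moduli is the orthogonal modular variety
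$\K(S)=\Gamma(S)^{+}\backslash\Omega^{+}_{\widetilde{NS}(S)}$
attached to the algebraic Mukai lattice.
The Baily-Borel compactification $\overline{\K}(S)$ adds to it finitely many points and curves \cite{BB}.
Ma \cite{Ma} proved that the added points correspond bijectively to the twisted Fourier-Mukai (FM) partners of $S$.
By Bridgeland \cite{Br1}, a Zariski open subset of $\K(S)$ is a quotient of a space of stability conditions on $D^{b}(S)$.
Ma therefore asked whether the compactification itself can be obtained from degenerations of stability conditions in large volume limits (\cite{Ma}, Question 1.4).
In this paper we classify the degenerations which go to the boundary, and answer the question affirmatively.

Let $\Sigma$ be the manifold of those stability conditions in Bridgeland's component $\Stab(S)$ whose central charge $Z=(\Omega,\cdot)$ satisfies $(\Omega,\Omega)=0$.
Let $\Aut(S)$ be the group of autoequivalences preserving $\Stab(S)$.
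The open subset of $\K(S)$ mentioned above is $\Aut(S)\backslash\Sigma/\C$.
A {\it degeneration} is a pair $(\sigma,\Phi)$, where $\sigma:\{\im\tau>y_{0}\}\to\Sigma$ is holomorphic, $\Phi\in\Aut(S)$, and
\[
\sigma(\tau+1)\in\Phi\sigma(\tau)\cdot\C .
\]
It is a family over the punctured disc with coordinate $q=e^{2\pi i\tau}$, and $\Phi$ is its {\it monodromy}.
A power of $\Phi$ acts unipotently on the Mukai lattice, with logarithm $n$ satisfying $n^{3}=0$.
As for degenerations of $K3$ surfaces (\cite{Ku}, \cite{FS}), we speak of {\it Type I, II} or {\it III} according as $n=0$, $n\ne0=n^{2}$, or $n^{2}\ne0$.
The degenerations of Type II and III are those which leave $\K(S)$.
An object $E$ is {\it light} if its mass, measured at unit volume, tends to zero:
\[
m_{\sigma(iy)}(E)\,\big/\,(\Omega(iy),\overline{\Omega(iy)})^{1/2}\longrightarrow0\qquad(y\to\infty).
\]

The main theorem describes these degenerations in terms of objects and functors.
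We write $\sigma_{z}$ for the standard stability condition with complexified K\"ahler class $z$, and $T_{A}$ for the spherical twist along $A$.

\begin{theorem}[Proposition \ref{normal form}, Theorems \ref{light} and \ref{monodromy}]\label{main1}
Let $(\sigma,\Phi)$ be a degeneration of Type II or III.
After a finite base change, a rescaling of $\sigma$ and a shift of $\Phi$, there are a twisted $K3$ surface $(Y,\alpha)$, an equivalence $D^{b}(S)\simeq D^{b}(Y,\alpha)$ and a nef line bundle $L$ on $Y$ with the following properties.

$(1)$ We have $\sigma(iy)=\sigma_{iyL+h(q)}$ for $y\gg0$, where $h$ is holomorphic at $q=0$.

$(2)$ The morphism $\varphi:Y\to\overline{Y}$ defined by $L$ is a genus one fibration in Type II, and is birational in Type III.
An object is light if and only if it is supported on finitely many fibres of $\varphi$.

$(3)$ We have $\Phi\simeq(L\otimes-)\circ T_{A_{1}}\circ\cdots\circ T_{A_{m}}$ for some $m\geq0$ and light spherical sheaves $A_{j}$.
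\end{theorem}

No inverse twist occurs in $(3)$.
Because of this, the variety $\overline{Y}$ can be read off from the monodromy alone.
Regarding FM functors as their kernels, we put
\[
R(\Phi):=\bigoplus_{k\geq0}\Hom({\rm id},\Phi^{k}).
\]
This is a graded ring under composition of functors.

\begin{theorem}[Theorem \ref{ring}]\label{main2}
In the situation of Theorem \ref{main1} we have $R(\Phi)\simeq\bigoplus_{k\geq0}H^{0}(Y,L^{k})$.
In particular $R(\Phi)$ is commutative and finitely generated.
In Type II, ${\rm Proj}\,R(\Phi)$ is $\proj^{1}$.
In Type III it is a $K3$ surface with rational double points, and its minimal resolution underlies the twisted FM partner which Ma attaches to the limiting cusp.
\end{theorem}

The light objects which are orthogonal to all light spherical objects form a direct sum of indecomposable categories, the {\it light blocks}.
Each block carries a limit stability condition, well defined up to $\C$ (Corollary \ref{blocks}).
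Two degenerations of Type II or III are called {\it equivalent} if an element of $\Aut(S)$ carries a light block of the first, with its limit stability condition, to a light block of the second.
Two degenerations of Type I are called equivalent if an element of $\Aut(S)$ matches their limit central charges up to a scalar.

\begin{theorem}[Theorem \ref{compactification}]\label{main3}
The equivalence classes of degenerations are in canonical bijection with the points of $\overline{\K}(S)$.
The function field of $\overline{\K}(S)$ consists of the $\Aut(S)$-invariant meromorphic functions on $\Sigma/\C$ which have no essential singularity along any degeneration.
The local ring at a point consists of those which are bounded along every degeneration in the corresponding class.
\end{theorem}

A variety is determined by its function field and its local rings.
So Theorem \ref{main3} constructs the projective variety $\overline{\K}(S)$ from stability conditions on $D^{b}(S)$.

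The closest earlier work is that of Hartmann \cite{Ha}.
He explained Ma's bijection for standard cusps by paths of stability conditions, and classified the paths lying over linear degenerations to such cusps.
Theorem \ref{main1} treats arbitrary holomorphic degenerations, the non-standard cusps and the boundary curves.
Large volume limits in an ample direction were studied in \cite{Br1}, \cite{Ba}, and other kinds of limits in \cite{Bol}, \cite{HJR}, \cite{RV}.
The wall-crossing in Sect.\ref{sec4.1} follows Bridgeland (\cite{Br1} \S12, \cite{Br2}).
The definition of $R(\Phi)$ imitates Orlov's description of the canonical ring by the Serre functor \cite{Or}.
The idea that limits at infinite distance are governed by their light states and by fibrations comes from physics (see \cite{LLW}).

We do not describe the monodromy functor in Type I, and we do not treat families in $\Stab(S)$ with $(\Omega,\Omega)\ne0$.
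The restriction to the component $\Stab(S)$ is harmless, since Ouchi \cite{Ou} has shown that the autoequivalences permute the components transitively.
That result is not used below.

Sect.\ref{sec2.1} collects the results we quote, and Sect.\ref{sec2.2} studies objects of small mass at large volume.
In Sect.\ref{sec3} a degeneration is put in normal form and its light objects are determined.
Sect.\ref{sec4} is devoted to the monodromy and to Theorem \ref{main2}.
Theorem \ref{main3} and some examples occupy Sect.\ref{sec5}.

\begin{notation*}
For a twisted $K3$ surface $(Y,\alpha)$ we fix a B-field lift $B$.
We write $\widetilde{H}(Y,B,\Z)$ for the twisted Mukai lattice and $N(Y)$ for its algebraic part, so that $N(S)=\widetilde{NS}(S)$.
The Mukai pairing is $((r,c,s),(r',c',s'))=c\cdot c'-rs'-r's$.
A {\it root} is a lattice vector of square $-2$.
The group $\Gamma(S)^{+}$ consists of the orientation-preserving isometries of $N(S)$ which extend to Hodge isometries of the Mukai lattice.
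Stability conditions are numerical and have the support property.
The {\it stable factors} of an object are the Jordan-H\"older factors of its Harder-Narasimhan (HN) factors, and its mass $m_{\sigma}$ is the sum of their $|Z|$.
The twist $T_{A}$ is the cone of $\RHom(A,-)\otimes A\to{\rm id}$ (\cite{ST}).
\end{notation*}

\section{Stability conditions at large volume}\label{sec2}

\subsection{Preliminaries}\label{sec2.1}

Let $\mathcal{P}^{+}(Y)\subset N(Y)_{\C}$ be the set of vectors whose real and imaginary parts form a positively oriented basis of a positive-definite plane.
Let $\mathcal{P}_{0}^{+}(Y)$ be the complement in it of the hyperplanes orthogonal to roots.
Let ${\rm Aut}^{\dagger}_{0}\subset\Aut$ be the subgroup acting trivially on the Mukai lattice.

\begin{theorem}\label{quoted}
$(1)$ {\rm (\cite{Br1}, Theorem 1.1)}
The central charge $\Stab(S)\to\mathcal{P}^{+}_{0}(S)$ is a Galois covering with group ${\rm Aut}^{\dagger}_{0}(S)$.

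$(2)$ {\rm (\cite{HS}; \cite{BM2}, Theorem 2.12)}
Every orientation-preserving Hodge isometry between the Mukai lattices of two twisted $K3$ surfaces is induced by an equivalence which matches the components $\Stab$.

$(3)$ {\rm (\cite{Ma}, Proposition 3.3 and the proof of Proposition 3.4)}
Let $e\in N(S)$ be primitive and isotropic, and let $(Y,\alpha)$ be the twisted FM partner attached to the cusp $[e]$.
There is an orientation-preserving Hodge isometry $\widetilde{H}(S,\Z)\simeq\widetilde{H}(Y,B,\Z)$ sending $e$ to $(0,0,1)$.
\end{theorem}

By $(2)$, statement $(1)$ holds for the partners in $(3)$ as well, and $\Aut(S)$ maps onto $\Gamma(S)^{+}$.

The following facts will be used freely.
The mass of an object is continuous in $\sigma$, and mass is subadditive in exact triangles (\cite{Ik}, Proposition 3.3).
For a fixed object, stability is an open condition and semistability is a closed one (\cite{BM1}, Proposition 3.3).
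An object $E$ with $\Hom(E,E)=\C$ in the heart of a t-structure has $v(E)^{2}\geq-2$.
For $\Omega$ in a compact subset of $\mathcal{P}^{+}(Y)$, only finitely many $v\in N(Y)$ satisfy $v^{2}\geq-2$ and $|(\Omega,v)|\leq1$, because $\Omega^{\perp}\subset N(Y)_{\R}$ is negative-definite.

Let $z=\beta+i\omega$, with $\beta\in B+NS(Y)_{\R}$ and $\omega$ in the positive cone of $NS(Y)_{\R}$.
Put $Z_{z}=(e^{z},\cdot)$.
Every isotropic vector in $\mathcal{P}^{+}(Y)$ is a multiple of a unique $e^{z}$.
If $e^{-\beta}v=(r,c,s)$, then $c\in NS(Y)_{\R}$ and
\[
Z_{z}(v)=\tfrac{1}{2}r\omega^{2}-s+i\,c\cdot\omega .
\]
The vectors of rank $0$ in $N(Y)$ are the $(0,c,k)$ with $c\in NS(Y)$ and $k\in\Z$.
For them we have $Z_{z}(0,c,k)=c\cdot z-k$.

Suppose that $\omega$ is ample and $\omega^{2}>2$.
Define the slope of a torsion-free twisted sheaf by $c\cdot\omega/r$.
Let $\mathcal{T}$ consist of the sheaves whose torsion-free part has only positive HN slopes, and let $\mathcal{F}$ consist of the torsion-free sheaves with only non-positive HN slopes.
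The heart $\mathcal{A}=\langle\mathcal{F}[1],\mathcal{T}\rangle$ and the charge $Z_{z}$ define a stability condition $\sigma_{z}\in\Stab(Y,\alpha)$, which depends continuously on $z$.
It is the only stability condition with central charge $Z_{z}$ for which all skyscraper sheaves $\OO_{x}$ are stable of phase $1$ (\cite{Br1} \S\S10--11; \cite{HMS} \S3.1 for the twisted case).

The ample cone is convex.
So by the covering property, $z\mapsto\sigma_{z}$ extends continuously to all $z$ such that $\omega$ is nef, $\omega^{2}>2$ and $e^{z}\in\mathcal{P}_{0}^{+}(Y)$.
We keep the notation $\sigma_{z}$ for this extension.
For a line bundle $L$ we have $L\otimes\sigma_{z}=\sigma_{z+L}$.

\subsection{Objects of small mass}\label{sec2.2}

Throughout this subsection we assume $\omega^{2}>4$ and write $Z=Z_{z}$.

\begin{lemma}\label{numerical}
Let $v\in N(Y)$ have rank $r\ne0$.
If $v^{2}\geq-2$ and $|\im Z(v)|<\omega^{2}/8$, then $r\,\re Z(v)>r^{2}\omega^{2}/8$.
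In particular, a vector with $v^{2}\geq-2$ and $|Z(v)|<\omega^{2}/8$ has rank $0$.
\end{lemma}

\begin{proof}
The Hodge index theorem gives $rs\leq1+c^{2}/2\leq1+(c\cdot\omega)^{2}/2\omega^{2}$.
Hence $r\,\re Z(v)>r^{2}\omega^{2}(\frac12-\frac14-\frac1{128})$.
\end{proof}

Let $\omega$ be ample, and let $G\ne0$ be a torsion-free sheaf in $\mathcal{T}$ or in $\mathcal{F}$.
The values of $\im Z$ on the slope-stable factors of $G$ have a common sign.
Applying Lemma \ref{numerical} to each factor, we get
\begin{equation}\label{eqn:positive}
|\im Z(G)|<\omega^{2}/8\quad\Longrightarrow\quad\re Z(G)>0 .
\end{equation}

\begin{lemma}\label{small}
A $\sigma_{z}$-stable object $F$ with $|Z(F)|<\omega^{2}/8$ is a shift of a torsion sheaf.
\end{lemma}

\begin{proof}
By openness of stability we may assume that $\omega$ is ample.
After a shift, $F\in\mathcal{A}$.
Its rank is $0$ by Lemma \ref{numerical}.
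Thus the torsion-free sheaves $G'=H^{-1}(F)$ and $G=H^{0}(F)/{\rm torsion}$ have the same rank.
In $\mathcal{A}$, the object $G'[1]$ is a subobject of $F$ and $G$ is a quotient.
If they were non-zero, $(\ref{eqn:positive})$ would show that $G'[1]$ has phase $>\frac12$ and $G$ has phase $<\frac12$.
This contradicts stability.
\end{proof}

For a torsion sheaf $E$ we put $M_{\beta}(E):=\sup\{-\re Z(E')\mid E'\subset E\}\geq0$.
This does not depend on $\omega$.
It is finite and locally bounded in $\beta$.
Indeed, write $v(E')=(0,c,k)$.
There are finitely many possibilities for $c$, and $k$ is bounded above because $\chi(V,E')\leq\dim\Hom(V,E)$ for a fixed twisted vector bundle $V$.

\begin{lemma}\label{torsion}
Let $E$ be a torsion sheaf with $\im Z(E)<\omega^{2}/8$.
Then
\[
m_{\sigma_{z}}(E)\leq\im Z(E)+\re Z(E)+2M_{\beta}(E).
\]
Suppose moreover that $\omega$ is ample and the right hand side is less than $\omega^{2}/8$.
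If $E$ is $Z$-(semi)stable in the abelian category of torsion sheaves, then it is $\sigma_{z}$-(semi)stable.
\end{lemma}

\begin{proof}
By continuity we may assume that $\omega$ is ample.
Let $G\subset E$ be the step of the HN filtration in $\mathcal{A}$ formed by the factors of phase $>\frac12$.
It is a sheaf in $\mathcal{T}$, and the kernel of the sheaf homomorphism $G\to E$ lies in $\mathcal{F}$.
Hence the torsion part of $G$ is a subsheaf of $E$.
Applying $(\ref{eqn:positive})$ to the torsion-free part, we obtain $-\re Z(G)\leq M_{\beta}(E)$.
The first assertion now follows from
\[
m_{\sigma_{z}}(E)\leq\im Z(E)-\re Z(G)+\re Z(E/G).
\]
Under the further assumption, all stable factors of $E$ are torsion sheaves by Lemma \ref{small}.
A filtration of $E$ by stable factors is then a filtration by subsheaves.
This gives the second assertion.
\end{proof}

\section{Degenerations and twisted Fourier-Mukai partners}\label{sec3}

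\subsection{Normal form}\label{sec3.1}

Let $(\sigma,\Phi)$ be a degeneration.
A {\it base change} replaces it by $(\sigma(k\tau),\Phi^{k})$, and a {\it rescaling} replaces $\sigma(\tau)$ by $\sigma(\tau)\cdot\lambda(\tau)$ with $\lambda$ holomorphic.
These operations do not change the light objects.
Neither does a shift of $\Phi$ or an increase of $y_{0}$.

The lines $\C\Omega(\tau)$ define a polarized variation of Hodge structure of $K3$ type on $N(S)$ over the punctured disc.
By the monodromy theorem (\cite{Sch}, Lemma 4.5), $\Phi$ acts unipotently on $N(S)$ after a base change.
We may also assume that it acts trivially on the transcendental lattice, whose group of Hodge isometries is finite.
Let $n$ be the logarithm.

If $n=0$, then $\C\Omega(\tau)$ converges in $\Omega^{+}_{N(S)}$ as $q\to0$ (\cite{Sch}, Corollary 4.11).
This is the limit central charge of the Introduction.

If $n\ne0$, the limit mixed Hodge structure shows that the non-trivial Jordan blocks of $n$ are two of size $2$, or one of size $3$ (\cite{Sch}, Theorem 6.16; cf.\ \cite{FS} \S1).
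We put $I={\rm Image}(n)$ in Type II and $I={\rm Image}(n^{2})$ in Type III.
This is a rational isotropic plane, respectively line.
Since $n$ is skew of rank $2$, for any primitive $e\in I\cap N(S)$ we can write
\begin{equation}\label{eqn:log}
n(x)=(x,e)\ell-(x,\ell)e,\qquad\ell\in e^{\perp}\otimes\Q .
\end{equation}

\begin{proposition}\label{normal form}
Let $(\sigma,\Phi)$ be of Type II or III.
Let $e\in I\cap N(S)$ be primitive, and let $(Y,\alpha)$ be the partner attached to $[e]$.
After a base change, a rescaling and a shift, there is an equivalence $D^{b}(S)\simeq D^{b}(Y,\alpha)$, sending $e$ to $(0,0,1)$, under which the following hold.

$(1)$ The central charge of $\sigma(\tau)$ is $Z_{z(\tau)}$ with $z(\tau)=\tau L+h(q)$.
Here $h$ is holomorphic on a disc $|q|\leq q_{0}$, and $L$ is the pullback of an ample line bundle by a contraction $\varphi:Y\to\overline{Y}$.
The morphism $\varphi$ is a genus one fibration in Type II and is birational in Type III.

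$(2)$ We have $\sigma(\tau+1)=\Phi\sigma(\tau)$, and $\Phi$ acts on the Mukai lattice by $e^{L}$.

$(3)$ There is $t_{0}$ with the following property.
Let $z=\beta+i\omega=(s+it)L+h(q)$ with $s\in\R$, $t\geq t_{0}$ and $|q|\leq q_{0}$.
Then $\omega$ lies in the positive cone, $\omega^{2}>16$, and every root of $NS(Y)$ orthogonal to $\omega$ is orthogonal to $L$.
If $q\ne0$, then $e^{z}\in\mathcal{P}_{0}^{+}(Y)$.
If $q$ is real and non-negative, then $\omega$ is nef.

$(4)$ We have $\sigma(iy)=\sigma_{z(iy)}$ for $y\gg0$.
\end{proposition}

\begin{proof}
By Theorem \ref{quoted} we may work on $(Y,\alpha)$, with $e=(0,0,1)$.
By $(\ref{eqn:log})$, $n$ is the multiplication by a class $L\in NS(Y)_{\Q}$, which is integral after a base change.
Rescale $\sigma$ so that $\Omega(\tau)=e^{z(\tau)}$.
Then $z(\tau+1)=z(\tau)+L$, so $z(\tau)-\tau L=h(q)$ is holomorphic on a punctured disc.
The stability conditions $\sigma(\tau+1)$ and $\Phi\sigma(\tau)$ lie in one $\C$-orbit and have the same central charge.
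They differ by a constant even shift, which we absorb into $\Phi$.
This gives $(2)$.

Let $a$ lie in the positive cone.
Since $\im(a\cdot z)>0$, we have $|e^{i\,a\cdot h(q)}|\leq|q|^{-a\cdot L/2\pi}$.
So $e^{i\,a\cdot h}$ is meromorphic at $q=0$.
It has a single-valued logarithm, hence neither a zero nor a pole there.
Therefore $h$ is holomorphic at $0$, and $L$ lies in the closure of the positive cone.
We have $L^{2}>0$ exactly in Type III.
Put $\eta=\im h$.
If $L^{2}=0$, the harmonic function $L\cdot\eta$ is positive on the punctured disc, hence also at $0$.
In both types it follows that $\omega=tL+\eta(q)$ lies in the positive cone for large $t$, and that $\omega^{2}\to\infty$ as $t\to\infty$, uniformly in $|q|\leq q_{0}$.

Let $C\in NS(Y)$ be a root with $C\cdot\omega=0$.
The Gram determinant of $L,\omega,C$ is non-negative by the Hodge index theorem.
This reads
\[
(C\cdot L)^{2}\,\omega^{2}\leq2\bigl((L\cdot\omega)^{2}-L^{2}\omega^{2}\bigr)=2\bigl((L\cdot\eta)^{2}-L^{2}\eta^{2}\bigr).
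\]
The right hand side is bounded.
So $C\cdot L=0$ once $t\geq t_{0}$, for a suitable $t_{0}$.

Next let $\delta\in N(Y)$ be a root with $Z_{z}(\delta)=0$, where $z$ is as in $(3)$.
By Lemma \ref{numerical} we have $\delta=(0,C,k)$, and $C\cdot\omega=0$.
Hence $C\cdot L=0$ and $Z_{z}(\delta)=C\cdot h(q)-k$.
For $q=e^{2\pi i\tau}\ne0$ this is the central charge of $\delta$ for $\sigma(\tau)$, which does not vanish.
Thus $e^{z}\in\mathcal{P}_{0}^{+}(Y)$ when $q\ne0$.

We claim that, after shrinking $q_{0}$, the sign of $C\cdot(tL+\eta(q))$ is constant on $\{t\geq t_{0},\ 0<q\leq q_{0}\}$ for every root $C$ of $NS(Y)$.
If $C\cdot L\ne0$, the function has no zero.
If $C\cdot L=0$, it equals $C\cdot\eta(q)$.
The root hyperplanes are locally finite at $t_{0}L+\eta(0)$, so only finitely many of these functions have a zero near $q=0$.
Each of them is real analytic at $q=0$.
This proves the claim.

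Hence an element $w$ of the Weyl group of $NS(Y)$ makes all these classes nef.
It lifts to a product of reflections in roots $(0,C,0)$, which is induced by an element of $\Aut$.
We apply this autoequivalence.
Then $(3)$ holds, and $L$ is nef.
A nef line bundle on a $K3$ surface is semiample, so $(1)$ holds after a further base change.

Finally, $\sigma(iy)$ and $\sigma_{z(iy)}$ are two lifts of one path in $\mathcal{P}_{0}^{+}(Y)$.
They coincide after we apply an element of ${\rm Aut}^{\dagger}_{0}$.
\end{proof}

We say that a degeneration satisfying $(1)$--$(4)$ is in {\it normal form}.

\subsection{Light objects}\label{sec3.2}

\begin{theorem}\label{light}
For a degeneration in normal form, an object of $D^{b}(Y,\alpha)$ is light if and only if it is supported on finitely many fibres of $\varphi$.
\end{theorem}

\begin{proof}
Write $z(iy)=\beta_{y}+i\omega_{y}$, and let $m_{y}$ be the mass for $\sigma(iy)$.
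Then $(\Omega,\overline{\Omega})=2\omega_{y}^{2}$.
We have $\omega_{y}^{2}\to\infty$ and $\omega_{y}^{2}=O(y^{2})$, while $\beta_{y}$ converges.

Let $E$ be a sheaf supported on finitely many fibres, with $v(E)=(0,c,k)$.
Then $c\cdot L=0$, so $Z(E)=c\cdot h(q)-k$ is bounded.
By Lemma \ref{torsion}, $m_{y}(E)$ is bounded.
By subadditivity the same holds for complexes with such support.
These objects are therefore light.

Conversely, let $E$ be light.
Choose $y\geq2t_{0}$ so large that $m_{y}(E)<\min(\omega_{y}^{2}/8,\,y/2)$.
By Lemma \ref{small}, each stable factor of $E$ is a shift of a torsion sheaf.
Let $c$ be the class of the support cycle of such a sheaf.
The class $\omega_{y}-\frac{y}{2}L$ is nef by Proposition \ref{normal form} $(3)$.
Hence
\[
\tfrac{y}{2}\,c\cdot L\leq c\cdot\omega_{y}\leq m_{y}(E)<\tfrac{y}{2},
\]
and the non-negative integer $c\cdot L$ vanishes.
So every stable factor, and hence $E$, is supported on finitely many fibres.
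\end{proof}

Let $\overline{Y}^{\circ}\subset\overline{Y}$ be the set of points whose fibre contains no $(-2)$-curve.
Its complement is finite.
For $b\in\overline{Y}^{\circ}$ the fibre $\varphi^{-1}(b)$ is a point in Type III, and an integral curve in Type II.
In the latter case we denote its class by $F$.
Let $\mathcal{D}_{b}$ be the category of objects supported on $\varphi^{-1}(b)$.

\begin{corollary}\label{blocks}
The light blocks are the categories $\mathcal{D}_{b}$ with $b\in\overline{Y}^{\circ}$.
The Mukai vectors of objects of $\mathcal{D}_{b}$ span $I$.
For $E\in\mathcal{D}_{b}$ and $y\gg0$, the HN filtration of $E$ for $\sigma(iy)$ is its HN filtration for the stability condition $\sigma_{\infty}$ on $\mathcal{D}_{b}$ whose heart consists of sheaves and whose central charge is
\[
Z_{\infty}(0,c,k)=c\cdot h(0)-k .
\]
The phases and the central charges of the factors converge to those for $\sigma_{\infty}$.
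\end{corollary}

\begin{proof}
A light spherical object has connected support and class $(0,c,k)$ with $c^{2}=-2$.
So it lies on a fibre outside $\overline{Y}^{\circ}$.
Conversely, the twisted line bundles on a $(-2)$-curve $C$ in a fibre are light and spherical.
They generate every $\OO_{x}$ with $x\in C$, so an object orthogonal to all of them has support disjoint from $C$.
Thus the light objects orthogonal to all light spherical objects form $\bigoplus_{b\in\overline{Y}^{\circ}}\mathcal{D}_{b}$.
Each $\mathcal{D}_{b}$ is indecomposable because the fibre is connected.
Its Mukai vectors span $\Q(0,0,1)$ in Type III, and $\Q(0,0,1)+\Q(0,F,0)$ in Type II.
In both cases this is $I$.

In Type III the sheaves in $\mathcal{D}_{b}$ are semistable of phase $1$, and the rest is clear.
In Type II we have $\im(F\cdot h(0))>0$.
The phases of the classes $(0,jF,k)$, $j\geq0$, are ordered by $k/j$, both for $Z_{\infty}$ and for every $Z_{z}$.
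Let $E\in\mathcal{D}_{b}$ be a $Z_{\infty}$-semistable sheaf and let $y\gg0$.
By Lemma \ref{torsion}, $E$ is $\sigma_{z}$-semistable for all $z$ near $z(iy)$ with ample imaginary part.
Hence it is $\sigma(iy)$-semistable, of the phase in $(0,1]$ given by $Z_{z(iy)}$.
We conclude by applying this to the finitely many $\sigma_{\infty}$-HN factors of a given object.
\end{proof}

\section{Monodromy}\label{sec4}

\subsection{Half-turns around a root}\label{sec4.1}

The next lemma is a twisted form of the case $(C_{k})$ of \cite{Br1}, Theorem 12.1.
We give a proof, since the direction of the twist is essential for us.

\begin{lemma}\label{half-turn}
Let $\delta=(0,C,k)$ be a root.
Let $z_{0}=\beta_{0}+i\omega_{0}$ satisfy $\omega_{0}^{2}>16$ and $Z_{z_{0}}(\delta)=0$, and assume that $\pm C$ are the only roots of $NS(Y)$ orthogonal to $\omega_{0}$.
Put $z(u)=z_{0}-\frac{u}{2}C$, so that $Z_{z(u)}(\delta)=u$.
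Let $\sigma(u)\in\Stab(Y,\alpha)$ be any lift of $e^{z(u)}$, defined on the universal cover of a small punctured disc.
Then there is a spherical object $A$ of class $\delta$, which is $\sigma(u)$-stable for $0<\arg u<\pi$, such that
\[
\sigma(e^{i\pi}u)=T_{A}\,\sigma(u).
\]
\end{lemma}

\begin{proof}
The statement is invariant under the elements of $\Aut$ which fix $(0,0,1)$.
Using reflections in roots of rank $0$, we may assume that $\omega_{0}$ is nef and that $C$ is a $(-2)$-curve.
Then $\im z(u)$ is ample for $\im u>0$.
Using ${\rm Aut}^{\dagger}_{0}$, we may assume that $\sigma(u)=\sigma_{z(u)}$ for $0<\arg u<\pi$.

Let $A$ be the twisted line bundle on $C$ of class $\delta$.
We have $Z(A(j))=u-j$.
By Lemma \ref{torsion}, $A$ and $A(-1)$ are stable for $0<\arg u<\pi$.
Fix $\varepsilon>0$ small and let $u_{0}=\varepsilon e^{i\pi}$.
For $\sigma(u_{0})=\sigma_{z(u_{0})}$ the objects $A$, $A(-1)[1]$ and $\OO_{x}$ are semistable of phase $1$, with masses $\varepsilon$, $1-\varepsilon$ and $1$.

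By Lemma \ref{small}, a stable factor of one of them is a shift of a torsion sheaf $G$ with $\Hom(G,G)=\C$, whose support cycle is orthogonal to $\omega_{0}$.
As $v(G)^{2}\geq-2$, this cycle is $0$ or $C$.
So $G$ is a skyscraper sheaf or some $A(j)$.
In the latter case $j\in\{0,-1\}$, since the mass is at most $1$.
Comparing classes and supports, we see that $A$, $A(-1)[1]$ and the $\OO_{x}$ with $x\notin C$ are $\sigma(u_{0})$-stable.

For $x\notin C$ we have $T_{A}\OO_{x}=\OO_{x}$.
For $x\in C$ we have $\RHom(A,\OO_{x})=\C\oplus\C[-1]$, which gives a non-split triangle
\[
A(-1)[1]\longrightarrow T_{A}\OO_{x}\longrightarrow A .
\]
When $\arg u$ is slightly larger than $\pi$, the first term has phase $<1$ and the last has phase $>1$.
A non-split extension of two stable objects becomes stable on this side of the wall.
So for each $x\in Y$, the object $T_{A}\OO_{x}$ is stable of phase $1$ when $\arg u$ is slightly larger than $\pi$.

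It stays so on the arc $|u|=\varepsilon$, $\pi<\arg u<2\pi$.
Otherwise it would acquire a stable factor of phase $1$ and mass $<1$.
By Lemma \ref{numerical} this factor has class $(0,c,k')$, with $c^{2}\geq-2$ and $c\cdot\im z(u)=0$.
No root is orthogonal to $\im z(u)$, so $c=0$.
Then the mass is at least $1$, a contradiction.

On this arc, therefore, all $\OO_{x}$ are stable of phase $1$ for $T_{A}^{-1}\sigma(u)$, whose central charge is $Z_{z(-u)}$.
Hence $T_{A}^{-1}\sigma(u)=\sigma_{z(-u)}=\sigma(e^{-i\pi}u)$.
The identity extends to all $u$ by the uniqueness of lifts.
\end{proof}

\subsection{The monodromy functor}\label{sec4.2}

\begin{theorem}\label{monodromy}
Let $(\sigma,\Phi)$ be in normal form.
There are spherical sheaves $A_{1},\dots,A_{l}$ $(l\geq0)$, each supported on a fibre of $\varphi$, such that $\Hom(A_{i},A_{j})=0$ for $i\ne j$ and
\[
\Phi\simeq(L\otimes-)\circ T_{A_{i_{1}}}\circ\cdots\circ T_{A_{i_{m}}}
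\]
for some indices $i_{1},\dots,i_{m}$.
\end{theorem}

\begin{proof}
{\it Step 1: separating the line bundle.}
Fix $y\gg0$ and put $\rho=e^{-2\pi y}$.
By Proposition \ref{normal form} $(3)$, the points
\[
(s+iy)L+h(\rho e^{2\pi i\theta}),\qquad(s,\theta)\in[0,1]^{2},
\]
define a map from the square to $\mathcal{P}_{0}^{+}(Y)$.
Lift it to $\Stab(Y,\alpha)$, starting from $\sigma(iy)$ at $(0,0)$.
Along the diagonal the lift is $\sigma(iy+s)$, so its value at $(1,1)$ is $\Phi\sigma(iy)$.
Along the edge $\theta=0$ it is $\sigma_{z(iy)+sL}$, which ends at $L\otimes\sigma(iy)$.
The lift of the edge $s=0$ ends at $\Theta\sigma(iy)$ for some $\Theta\in{\rm Aut}^{\dagger}_{0}$, and the lift of the edge $s=1$ is its image under $L\otimes-$.
Since ${\rm Aut}^{\dagger}_{0}$ acts freely, we get $\Phi\simeq(L\otimes-)\circ\Theta$.

So $\Theta$ is the deck transformation of the loop $\gamma(\theta)=iyL+h(\rho e^{2\pi i\theta})$, lifted from $\sigma_{\gamma(0)}$.
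We may now shrink $\rho$ while keeping $y$ fixed, because $\sigma_{\gamma(0)}$ stays defined.

{\it Step 2: the chambers.}
Put $z_{0}=iyL+h(0)$, and let $\Delta$ be the set of roots $\delta$ with $Z_{z_{0}}(\delta)=0$.
It is a finite root system.
Its elements have the form $(0,C,k)$ with $C\cdot L=0$, and $\delta\mapsto C$ is injective on its span.
The Weyl group of $\Delta$ acts on the variable $z$ by affine maps fixing $z_{0}$.
Choose an invariant convex neighbourhood $U$ of $z_{0}$ on which $\omega^{2}>16$, and a number $\varepsilon\in(0,1)$, with the following property:
for $z\in U$, a vector $v\ne0$ with $v^{2}\geq-2$ satisfies $|Z_{z}(v)|<\varepsilon$ if and only if $v\in\Delta$.
We take $\rho$ so small that $\gamma$ lies in $U$.

The real hyperplanes $\im Z_{z}(\delta)=0$, $\delta\in\Delta$, cut $U$ into convex Weyl chambers.
Let $\mathfrak{c}$ be the chamber containing the points with ample imaginary part, and let $\delta_{1},\dots,\delta_{l}$ be its simple roots.
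Let $\widetilde{\mathfrak{c}}$ be the lift of $\mathfrak{c}$ which agrees with $\sigma_{z}$ at those points.

We apply Lemma \ref{half-turn} at a general point of the face of $\mathfrak{c}$ where $Z_{z}(\delta_{i})=0$.
It gives a spherical object $A_{i}$ of class $\delta_{i}$ which is stable at some point of $\widetilde{\mathfrak{c}}$.
After an even shift its phase lies in $(0,1)$.
Then $A_{i}$ is stable on the whole of $\widetilde{\mathfrak{c}}$.
Indeed, if it became strictly semistable, its stable factors would have mass $<\varepsilon$, and their classes would be two or more positive roots of $\Delta$ with sum $\delta_{i}$.

By Lemma \ref{small}, $A_{i}$ is a torsion sheaf.
Its support is connected and orthogonal to $L$, so it lies in a fibre of $\varphi$.
There is a point of $\mathfrak{c}$ where all $Z_{z}(\delta_{i})$ are purely imaginary.
There the $A_{i}$ are non-isomorphic stable objects of the same phase.
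Hence $\Hom(A_{i},A_{j})=0$ for $i\ne j$.

The wall $\im Z_{z}(\delta_{i})=0$ of $\mathfrak{c}$ has two convex halves, distinguished by the sign of $Z_{z}(\delta_{i})$.
By Lemma \ref{half-turn}, a path which leaves $\widetilde{\mathfrak{c}}$ through the half $Z_{z}(\delta_{i})<0$ enters $T_{A_{i}}\widetilde{\mathfrak{c}}$.
More generally, let $\Psi$ be a product of the $T_{A_{j}}$.
A path which leaves $\Psi\widetilde{\mathfrak{c}}$ through the negative half of a wall enters $\Psi T_{A_{i}}\widetilde{\mathfrak{c}}$ for some $i$.

{\it Step 3: positivity.}
For $\delta=(0,C,k)\in\Delta$, the holomorphic function $C\cdot h(q)-k$ has an isolated zero at $q=0$.
So for small $\rho$, the argument of $Z_{\gamma(\theta)}(\delta)$ has positive derivative in $\theta$.
This property is preserved by $C^{1}$-small perturbations of $\gamma$.
We translate $\gamma$ by $i$ times a small ample class, so that its lift starts in $\widetilde{\mathfrak{c}}$.
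We then perturb it so that it meets one wall at a time.
Neither operation changes $\Theta$.

The simple roots of a chamber have their central charges in the upper half-plane, and along $\gamma$ these turn counterclockwise.
Thus $\gamma$ leaves every chamber through the negative half of a wall.
Its lift therefore ends in $\Psi\widetilde{\mathfrak{c}}$ with $\Psi=T_{A_{i_{1}}}\circ\cdots\circ T_{A_{i_{m}}}$.
The action of $\Psi$ on the Mukai lattice is an element of the Weyl group of $\Delta$ which preserves $\mathfrak{c}$, so it is trivial.
Hence $\Psi\in{\rm Aut}^{\dagger}_{0}$, and $\Psi\simeq\Theta$.
\end{proof}

\subsection{The ring of the monodromy}\label{sec4.3}

\begin{theorem}\label{ring}
For a degeneration in normal form, there is an isomorphism of graded rings $R(\Phi)\simeq\bigoplus_{k\geq0}H^{0}(Y,L^{k})$.
In particular ${\rm Proj}\,R(\Phi)\simeq\overline{Y}$.
\end{theorem}

\begin{proof}
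Let $\mathcal{S}$ be the extension closure of the objects $A_{j}[p]$ with $p\geq0$.
We have $T_{A_{i}}^{-1}A_{i}=A_{i}[1]$.
For $j\ne i$, the complex $\RHom(A_{j},A_{i})$ is concentrated in degree $1$ by Serre duality.
So $T_{A_{i}}^{-1}A_{j}$ is an extension of $A_{j}$ by copies of $A_{i}$.
Moreover $L^{-1}\otimes A_{j}\simeq A_{j}$, since $L$ is trivial near each fibre of $\varphi$.

Call a {\it word} any composite of the functors $L\otimes-$ and $T_{A_{i}}$.
We have just seen that $\Psi^{-1}$ preserves $\mathcal{S}$ for every word $\Psi$.
As the $A_{i}$ are sheaves, it follows that
\begin{equation}\label{eqn:vanishing}
\Ext^{p}(\Psi^{-1}A_{i},A_{i})=0\qquad(p<0).
\end{equation}

Let $\Psi_{1},\Psi_{2}$ be words and let $A=A_{i}$.
The morphism ${\rm id}\to T_{A}$ gives an exact triangle of kernels
\[
(\Psi_{2}^{-1}A)^{\vee}\boxtimes\Psi_{1}A\longrightarrow\Psi_{1}\Psi_{2}\longrightarrow\Psi_{1}T_{A}\Psi_{2}.
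\]
By Grothendieck duality for the diagonal of $Y\times Y$,
\[
\Ext^{p}\bigl({\rm id},(\Psi_{2}^{-1}A)^{\vee}\boxtimes\Psi_{1}A\bigr)\simeq\Ext^{p-2}(\Psi_{1}^{-1}\Psi_{2}^{-1}A,A).
\]
This vanishes for $p=0,1$ by $(\ref{eqn:vanishing})$.
Hence $\Hom({\rm id},\Psi_{1}\Psi_{2})\to\Hom({\rm id},\Psi_{1}T_{A}\Psi_{2})$ is bijective.

By Theorem \ref{monodromy}, the morphisms ${\rm id}\to T_{A_{i}}$ give a morphism $\iota:(L\otimes-)\to\Phi$.
Its $k$-th power $\iota^{k}:(L^{k}\otimes-)\to\Phi^{k}$ is obtained by inserting twists one at a time.
So it induces a bijection
\[
H^{0}(Y,L^{k})=\Hom({\rm id},L^{k}\otimes-)\longrightarrow\Hom({\rm id},\Phi^{k}).
\]
These bijections respect products, by the interchange law for composition of kernels.
\end{proof}

In Type III the surface $Y$ is the minimal resolution of $\overline{Y}$, and $(Y,\alpha)$ was chosen as the partner attached to $[e]$.
We shall see in $(\ref{eqn:limit})$ that $[e]$ is the limiting cusp.
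This proves Theorem \ref{main2}.

\section{The Baily-Borel compactification}\label{sec5}

\subsection{Construction from degenerations}\label{sec5.1}

Let $D=\Omega^{+}_{N(S)}\subset\proj(N(S)_{\C})$.
Let $D^{\ast}$ be the union of $D$ with its rational boundary components.
These are a point $\proj(I_{\C})$ for each rational isotropic line $I$, and a half-plane in $\proj(I_{\C})$ for each rational isotropic plane $I$.
The normal projective variety $\overline{\K}(S)$ has underlying set $\Gamma(S)^{+}\backslash D^{\ast}$.

A degeneration defines a holomorphic map from the punctured disc to $\K(S)$.
By Borel's theorem \cite{Bo}, it extends to a map from the disc to $\overline{\K}(S)$.
We call the value at $0$ the {\it limit} of the degeneration.
It is the class of the point
$p=\lim_{y\to\infty}\C\Omega(iy)\in D^{\ast}$
(see \cite{Sc} \S2, \cite{AE} \S7).
In Type I we have $p\in D$.
In normal form, the formula $\Omega=(1,z,z^{2}/2)$ gives
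\begin{equation}\label{eqn:limit}
p=\C(0,F,F\cdot h(0))\quad\text{in Type II},\qquad p=\C(0,0,1)\quad\text{in Type III}.
\end{equation}

Let $\mathbb{F}$ be the set of $\Aut(S)$-invariant meromorphic functions $f$ on $\Sigma/\C$ such that $f(\sigma(\tau))$ is meromorphic at $q=0$ for every degeneration.
Here and below, degenerations contained in the polar locus of $f$ are disregarded.

\begin{theorem}\label{compactification}
$(1)$ Every point of $\overline{\K}(S)$ is the limit of a degeneration.
Two degenerations have the same limit if and only if they are equivalent.
Types I, II and III correspond to $\K(S)$, to the boundary curves and to the $0$-dimensional cusps respectively.

$(2)$ The function field of $\overline{\K}(S)$ is $\mathbb{F}$.
The local ring at a point $\xi$ consists of the $f\in\mathbb{F}$ which are bounded near $q=0$ along every degeneration with limit $\xi$.
\end{theorem}

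\begin{proof}
Let $\K'\subset\K(S)$ be the complement of the images of the root hyperplanes and of the points of $D$ with stabilizer larger than $\{\pm1\}$.
It is a dense Zariski open subset.
By Theorem \ref{quoted}, the map $\Sigma/\C\to\K(S)$ is a Galois covering over $\K'$, and its deck transformations come from $\Aut(S)$.
The $\C$-bundle $\Sigma\to\Sigma/\C$ becomes trivial over a half-plane.
Hence every holomorphic map from a punctured disc to $\K'$ comes from a degeneration.

$(1)$ Through any point of $\overline{\K}(S)$ there is a curve meeting $\K'$.
This gives the first assertion.
The assertion on the types follows from $(\ref{eqn:limit})$.
In Type I the criterion for equal limits holds because $\Aut(S)$ maps onto $\Gamma(S)^{+}$.
It remains to treat Types II and III.

By Corollary \ref{blocks} and $(\ref{eqn:limit})$, the point $p$ is determined by any one light block with its limit stability condition.
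Indeed, the block determines $I$.
The line $p$ is $I_{\C}$ in Type III, and is the kernel of $Z_{\infty}$ on $I_{\C}$ in Type II.
So equivalent degenerations have the same limit.

Conversely, suppose that two degenerations have the same limit.
After applying an element of $\Aut(S)$ to one of them, we may assume that they have the same point $p$, and hence the same $I$.
We run the proof of Proposition \ref{normal form} for both, with the same $e$ and the same initial equivalence $D^{b}(S)\simeq D^{b}(Y,\alpha)$.
The further autoequivalences used there belong to $\Aut$.
They act on the Mukai lattice through elements $w$, $w'$ of the Weyl group of $NS(Y)$.

In Type III, choose a point $x\in Y$ outside the exceptional loci of both contractions.
The objects supported at $x$ form a light block of both normal forms, with the same limit stability condition.

In Type II, the classes $L$ and $L'$ are initially positive multiples of one primitive isotropic class $F$.
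Both $wF$ and $w'F$ are nef.
A Weyl group orbit contains only one nef class, so $wF=w'F$.
Thus $w$ and $w'$ agree on $I$.
The two normal forms therefore have the same fibration $\varphi$ and the same point $p$.
By Corollary \ref{blocks} and $(\ref{eqn:limit})$, they have the same light blocks and the same limit stability conditions.

$(2)$ A rational function on $\overline{\K}(S)$ belongs to $\mathbb{F}$ by Borel's theorem.
Conversely, $f\in\mathbb{F}$ descends to a meromorphic function on $\K'$.
Take a smooth projective compactification of $\K'$ with normal crossing boundary.
Near a smooth point of the boundary, $\K'$ is the product of a punctured disc and a polydisc.
The restriction of $f$ to the punctured disc is meromorphic at the centre for all parameters in a dense open subset of the polydisc.
By Levi's extension theorem (\cite{Si}, Chapter 1), this implies that $f$ is meromorphic near that boundary point.
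Meromorphic functions also extend across analytic subsets of codimension $2$.
So $f$ is meromorphic on the compactification, and hence rational.

If $f$ is regular at $\xi$, it is bounded along every degeneration with limit $\xi$.
Suppose that it is not regular at $\xi$.
By normality, $\xi$ lies on a polar divisor of $f$.
So $(\xi,\infty)$ belongs to the closure of the graph of $f$ in $\overline{\K}(S)\times\proj^{1}$.
Choose an analytic arc in this closure, centred at $(\xi,\infty)$, whose other points lie over $\K'$ and outside the polar locus.
It comes from a degeneration with limit $\xi$ along which $f$ is unbounded.
\end{proof}

\subsection{Examples}\label{sec5.2}

\begin{example}
Every triple $(Y,\alpha,L)$ occurs, where $(Y,\alpha)$ is a twisted FM partner of $S$ and $L\ne0$ is nef.
Take $h_{0}$ with ample imaginary part and put $\sigma(\tau)=\sigma_{\tau L+h_{0}}$.
The monodromy is $L\otimes-$.
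\end{example}

\begin{example}
The twists in Theorem \ref{monodromy} occur as well.
Let $L$ be nef and big, and let $C$ be the only curve with $C\cdot L=0$.
Choose $\beta$ with $\beta\cdot C=0$, and let $A$ be the twisted line bundle on $C$ of class $(0,C,0)$.
For $m\geq1$ consider the degeneration with
\[
z(\tau)=\tau L+\beta-\tfrac{i}{2}\,q^{m}C,\qquad\sigma(iy)=\sigma_{z(iy)} .
\]
Here $Z(A)=iq^{m}$.
By Lemma \ref{half-turn}, the monodromy is $(L\otimes-)\circ T_{A}^{2m}$.
The limit and the ring $R(\Phi)$ do not depend on $m$, and ${\rm Proj}\,R(\Phi)$ is the nodal surface obtained by contracting $C$.
\end{example}

\begin{example}
Let $S$ have Picard number $1$.
Its partners contain neither $(-2)$-curves nor genus one pencils.
So Type II does not occur, and in Type III the monodromy in normal form is the tensor product with an ample line bundle.
If $S$ has degree $8$, there are two cusps (\cite{Ma}, end of \S5).
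At one of them ${\rm Proj}\,R(\Phi)$ is the intersection of three quadrics $S\subset\proj^{5}$.
At the other it is the moduli space with Mukai vector $(2,H,2)$, a double plane branched along a sextic.
\end{example}

\begin{thebibliography}{99}

\bibitem{AE} V. Alexeev, P. Engel, {\it Compact moduli of $K3$ surfaces}. Ann. of Math. {\bf 198} (2023).

\bibitem{BB} W. L. Baily, A. Borel, {\it Compactification of arithmetic quotients of bounded symmetric domains}. Ann. of Math. {\bf 84} (1966).

\bibitem{Ba} A. Bayer, {\it Polynomial Bridgeland stability conditions and the large volume limit}. Geom. Topol. {\bf 13} (2009).

\bibitem{BM1} A. Bayer, E. Macr\`i, {\it The space of stability conditions on the local projective plane}. Duke Math. J. {\bf 160} (2011).

\bibitem{BM2} A. Bayer, E. Macr\`i, {\it MMP for moduli of sheaves on $K3$s via wall-crossing: nef and movable cones, Lagrangian fibrations}. Invent. Math. {\bf 198} (2014).

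\bibitem{Bol} B. Bolognese, {\it A local compactification of the Bridgeland stability manifold}. arXiv:2006.04189.

\bibitem{Bo} A. Borel, {\it Some metric properties of arithmetic quotients of symmetric spaces and an extension theorem}. J. Differential Geom. {\bf 6} (1972).

\bibitem{Br1} T. Bridgeland, {\it Stability conditions on $K3$ surfaces}. Duke Math. J. {\bf 141} (2008).

\bibitem{Br2} T. Bridgeland, {\it Stability conditions and Kleinian singularities}. Int. Math. Res. Not. (2009).

\bibitem{FS} R. Friedman, F. Scattone, {\it Type III degenerations of $K3$ surfaces}. Invent. Math. {\bf 83} (1986).

\bibitem{HJR} D. Halpern-Leistner, J. Jiang, A.-A. Robotis, {\it Quasi-convergence of stability conditions}. arXiv:2401.00600.

\bibitem{Ha} H. Hartmann, {\it Cusps of the K\"ahler moduli space and stability conditions on $K3$ surfaces}. Math. Ann. {\bf 354} (2012).

\bibitem{HMS} D. Huybrechts, E. Macr\`i, P. Stellari, {\it Stability conditions for generic $K3$ categories}. Compos. Math. {\bf 144} (2008).

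\bibitem{HS} D. Huybrechts, P. Stellari, {\it Proof of C\u ald\u araru's conjecture}. Adv. Stud. Pure Math. {\bf 45} (2006).

\bibitem{Ik} A. Ikeda, {\it Mass growth of objects and categorical entropy}. Nagoya Math. J. {\bf 244} (2021).

\bibitem{Ku} V. S. Kulikov, {\it Degenerations of $K3$ surfaces and Enriques surfaces}. Math. USSR Izv. {\bf 11} (1977).

\bibitem{LLW} S.-J. Lee, W. Lerche, T. Weigand, {\it Emergent strings from infinite distance limits}. J. High Energy Phys. (2022).

\bibitem{Ma} S. Ma, {\it On the $0$-dimensional cusps of the K\"ahler moduli of a $K3$ surface}. Math. Ann. {\bf 348} (2010).

\bibitem{Or} D. Orlov, {\it Derived categories of coherent sheaves and equivalences between them}. Russian Math. Surveys {\bf 58} (2003).

\bibitem{Ou} G. Ouchi, {\it Connected components of spaces of stability conditions on twisted $K3$ surfaces}. arXiv:2612.44494.

\bibitem{RV} A.-A. Robotis, N. Vilches, {\it Degenerate complex structures on surfaces and stability conditions}. arXiv:2610.40035.

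\bibitem{Sc} F. Scattone, {\it On the compactification of moduli spaces for algebraic $K3$ surfaces}. Mem. Amer. Math. Soc. {\bf 70} (1987).

\bibitem{Sch} W. Schmid, {\it Variation of Hodge structure: the singularities of the period mapping}. Invent. Math. {\bf 22} (1973).

\bibitem{ST} P. Seidel, R. Thomas, {\it Braid group actions on derived categories of coherent sheaves}. Duke Math. J. {\bf 108} (2001).

\bibitem{Si} Y.-T. Siu, {\it Techniques of extension of analytic objects}. Marcel Dekker, 1974.

\end{thebibliography}

\end{document}
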